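\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Invasion by jumps in the non-local Fisher-KPP equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For rapidly decaying competition kernels, fronts in the non-local Fisher-KPP equation are known to have the logarithmic delay that Bramson found for the local equation. We show that the other half of Bramson's theorem, convergence to a travelling wave, is false. For a wide symmetric trapezoidal kernel with steep sides and a compactly supported initial condition, the front advances by jumps for all time. It stands still until a new colony appears one interaction range further on, and it leaves a regular pattern of colonies behind it. The profile of the solution has no limit, and the distance from the front to Bramson's curve oscillates forever. We also obtain a jumping pulsating front of minimal speed. The proofs use the Feynman-Kac formula and large deviations to construct an invariant set for the map which takes one jump to the next.
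\end{abstract}
\maketitle

\section{Introduction}

This article concerns the shape of the invasion front in the non-local Fisher-KPP equation
\begin{equation}\label{eq:main}
\frac{\partial u}{\partial t}=\tfrac12\Delta u+u(1-\phi*u),\quad t>0,\ x\in\R,\qquad u(0,\cdot)=u_0 .
\end{equation}
Here $u$ is a population density, and the probability density $\phi$ measures the competition between individuals at a given distance.

When $\phi$ is replaced by a point mass, \eqref{eq:main} becomes the local Fisher-KPP equation. For step-like initial conditions, Bramson \cite{Br} proved that its solutions satisfy
\begin{equation}\label{eq:bramson}
u(t,a(t)+x)\to W(x),\qquad a(t)=\sqrt2\,t-\tfrac{3}{2\sqrt2}\log t+\mathrm{const},
\end{equation}
where $W$ is a travelling wave. This statement gives both the location and the shape of the front.

In the non-local case the location is well understood. Hamel and Ryzhik \cite{HR} found the speed $\sqrt2$. For light-tailed kernels, Penington \cite{Pe} found the logarithmic term in \eqref{eq:bramson}, and Bouin, Henderson and Ryzhik \cite{BHR} obtained it with a bounded error for front-like data. Travelling waves of speed $\sqrt2$ also exist \cite{BNPR}. This leaves the question of whether solutions converge to them.

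Simulations suggest that for wide kernels they need not \cite{GVA,NPT}. Hamel and Ryzhik describe the pulsating fronts seen numerically, and note that these observations had not been proved. The work closest to ours is by Needham, Billingham, Ladas and Meyer \cite{NBLM}. Using numerics and formal asymptotics for a wide top-hat kernel, they found that new humps form periodically ahead of the front, at a spacing close to the half-width of the kernel. Rigorous results on patterns include periodic steady states \cite{HR}, and fronts joining small periodic states to $u=1$ near the onset of instability \cite{FH}. They do not describe the invasion of the empty state.

We prove that the mechanism described in \cite{NBLM} operates for all time when the sides of the top-hat are given any sufficiently steep finite slope.

\subsection{Main results}
Fix $w\in(0,\frac1{100}]$ throughout, and consider the trapezoid
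\[
\psi_w(x)=\min\big(1,(1-|x|)_+/w\big).
\]
Let $\mathcal K(c)$ be the set of even functions $\psi$ which are non-increasing on $[0,\infty)$, equal $1$ on $[0,0.95]$, vanish on $[1,\infty)$, have Lipschitz constant at most $2/w$, and satisfy $\|\psi-\psi_w\|_\infty\le c$. For every $c>0$ it contains $\psi_w$, as well as smooth functions. We take
\begin{equation}\label{eq:kernel}
\phi(x)=M^{-1}\psi(x/\ell),\qquad M=\ell\int\psi .
\end{equation}
Up to scaling, this is the same as fixing the kernel and multiplying the reaction term by $\mu=\ell^2$. We assume that
\begin{equation}\label{eq:data}
0\le u_0\le\ell^{1/4},\qquad u_0=0\text{ outside }[-\ell^{1/2},\ell^{1/2}],\qquad \int u_0\ge\ell^{-1}.
\end{equation}
Every bounded, compactly supported $u_0\ge0$ with positive integral satisfies \eqref{eq:data} once $\ell$ is large.

\begin{thm}\label{thm:jump}
For every $\theta\in(0,10^{-3})$ and $N\in\mathbb N$ there is $c>0$ such that the following holds. Let $\psi\in\mathcal K(c)$ and $\ell\ge1/c$, and let $u$ solve \eqref{eq:main} with \eqref{eq:kernel} and \eqref{eq:data}. Then there are infinite sequences $(T_k)_{k\ge1}$ and $(x_k)_{k\ge1}$ with
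\[
|x_{k+1}-x_k-\ell|\le\theta\ell,\qquad \ell/50\le T_{k+1}-T_k\le2\ell,
\]
such that for every $k$ and every $t\in[T_k+\theta\ell,\,T_{k+1}-\theta\ell]$, writing $J_j=x_k-j\ell+[-\theta\ell,\theta\ell]$,
\begin{gather*}
\Big|\frac1M\int_{J_j}u(t,x)\,dx-1\Big|\le\theta\qquad\text{for }j=0,\dots,N,\\
u(t,x)\le e^{-c\ell}\qquad\text{for all }x\ge x_k-(N+\tfrac12)\ell\text{ outside }J_0\cup\dots\cup J_N .
\end{gather*}
\end{thm}

The kernel is fixed here, and the description holds for all $k$. It therefore rules out \eqref{eq:bramson}. Let $X(t)=\sup\{x:u(t,x)\ge\frac12\}$.

\begin{thm}\label{thm:noconv}
In the setting of Theorem~\ref{thm:jump}, there is no function $a(t)=X(t)+O(1)$ for which $u(t,a(t)+\cdot)$ converges locally uniformly as $t\to\infty$. Moreover, $Y(t)=X(t)-\sqrt2\,t+\frac3{2\sqrt2}\log t$ satisfies
\[
Y(T_k+\theta\ell)-Y(T_k-\theta\ell)\ge(1-6\theta)\ell\qquad\text{for all }k\ge2 .
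\]
\end{thm}

Our last result gives an exactly periodic solution of the same kind.

\begin{thm}\label{thm:puls}
For $\psi$ and $\ell$ as in Theorem~\ref{thm:jump}, equation \eqref{eq:main} has a bounded positive solution, defined for all $t\in\R$, such that for some $d$ with $|d-\ell|\le\theta\ell$,
\[
u(t+d/\sqrt2,\,x+d)=u(t,x),\qquad \lim_{x\to\infty}u(t,x)=0,\qquad\liminf_{x\to-\infty}u(t,x)>0 .
\]
It satisfies the conclusions of Theorem~\ref{thm:jump}, and so is not a travelling wave.
\end{thm}

\begin{remark}
The trapezoid can be arbitrarily close to the top-hat in $L^1$, but $c$ depends on $w$ and the top-hat itself is not covered. We do not prove that solutions converge to the front of Theorem~\ref{thm:puls}, and we do not describe the pattern at unbounded distances behind the front.
\end{remark}

\subsection{Outline of the article}
After rescaling, a colony of unit mass cancels all growth on the flat part of the kernel. The population can grow only near the edge of its range, and the next colony appears there. The difficulty is to repeat this infinitely often. We know nothing about the solution far behind the front, which might push the colonies forward, and small errors might accumulate.

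Section~\ref{sec:prel} derives a variational problem in the limit $\ell\to\infty$. This approach goes back to Freidlin \cite{Fr}. It was used for competition models in \cite{DJMP,PG}, and in Feynman-Kac form by Champagnat and Henry \cite{CH}. We shall not need uniqueness for the limiting problem. In Section~\ref{sec:one} we show that the leading colony can hardly be pushed, whatever lies behind it, and that each jump strictly reduces the errors. In Section~\ref{sec:inv} this yields an invariant set for fixed large $\ell$. The theorems are proved in Section~\ref{sec:proofs}.

\subsection{Notation and main tools}
Put $\e=1/(\sqrt2\ell)$ and replace $u(t,x)$ by $u(t/\e,\ell x)/\int\psi$. The equation becomes
\begin{equation}\label{eq:eps}
\e u_t=\e^2u_{xx}+u(1-V),\qquad V=\psi*u .
\end{equation}
The mass $M$ becomes $1$ and the speed $\sqrt2$ becomes $2$. We use these variables unless stated otherwise, and always take $\e$ small. We write
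\[
S=-\e\log u,\qquad g(y)=\tfrac15(1-e^{-y}),\qquad\sigma=\tfrac1{50}.
\]
Note that $g(y)\le y/5$ for $y\ge0$, and $g(y)\ge y/8$ on $[0,1]$. Constants $C$ depend only on $w$. Inequalities for derivatives of Lipschitz functions are meant almost everywhere.

Let $p_s$ be the $N(0,2\e s)$ density. Under $\mathbb E_{x,y}$, let $B$ be a Brownian bridge with variance parameter $2\e$ from $x$ to $y$ in time $s$. The Feynman-Kac formula states that for $0<s\le t$,
\begin{equation}\label{eq:FK}
u(t,x)=\int p_s(x-y)\,u(t-s,y)\,\mathbb E_{x,y}\Big[e^{\e^{-1}\int_0^s(1-V(t-r,B(r)))dr}\Big]dy .
\end{equation}
We use the theorems of Schilder and Varadhan \cite{DZ} in the following form. Let $B$ be a Brownian motion or bridge with variance parameter $2\e_n\to0$. If functionals $F_n$ are uniformly bounded below and converge uniformly on compact sets of paths to a continuous $F$, then
\begin{equation}\label{eq:laplace}
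-\e_n\log\mathbb E\big[e^{-F_n(B)/\e_n}\big]\to\min_\gamma\Big(F(\gamma)+\tfrac14\int\dot\gamma^2\Big).
\end{equation}
Finally, by the spreading theorem of \cite{HR} (Theorem 1.3 in the arXiv version), every solution of \eqref{eq:eps} with bounded, non-negative, non-zero initial condition satisfies
\begin{equation}\label{eq:HR}
\liminf_{t\to\infty}\ \min_{|x|\le at}u(t,x)>0\qquad\text{for }0\le a<2 .
\end{equation}

\section{Preliminary results}\label{sec:prel}

All our initial conditions $v=u(0,\cdot)$ will be non-zero and satisfy
\begin{equation}\label{eq:basic}
0\le v\le1/\e,\qquad\int_{x-1/4}^{x+1/4}v\le1\quad\text{for all }x .
\end{equation}
This holds for the rescaled data \eqref{eq:data}.

\begin{lem}\label{lem:bounds}
The function $u(t,\cdot)$ satisfies \eqref{eq:basic} for $t\ge\e$. At all times $u\le e/\e$, $0\le V\le4$ and $|V_x|\le L:=8/w$. For $0<s\le t$ and $h\in\R$,
\begin{equation}\label{eq:semi}
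S(t,x+h)\le S(t,x)+hS_x(t,x)+Ls|h|+h^2/4s .
\end{equation}
There is $\Lambda=\Lambda(w)$ such that if $t\ge\sigma$ and $\min_{[d-1,d+1]}S(t,\cdot)\le1$, then
\begin{equation}\label{eq:lip}
|S_x(t,d+x)|\le(\Lambda-1)(1+|x|)\quad\text{for all }x .
\end{equation}
If $v=0$ on $[1,\infty)$, then $S_x(t,x)\ge(x-1)/2t-Lt/2$.
\end{lem}

\begin{proof}
As in \cite{HR}, consider the local mass $Q(t,x)=\int_{x-1/4}^{x+1/4}u(t,y)dy$. Since $\psi=1$ on $[-\frac12,\frac12]$, we have $\e Q_t\le\e^2Q_{xx}+Q(1-Q)$. Hence $Q\le1$, which gives the bounds on $V$. Formula \eqref{eq:FK} with $s=\e$ gives $u\le(e/2\sqrt\pi+o(1))/\e\le1/\e$ for $t\ge\e$. For $t\le\e$ it gives $u\le e/\e$.

Replacing $x$ by $x+h$ changes the expectation in \eqref{eq:FK} by a factor of at least $e^{-Ls|h|/2\e}$. Let $\bar y$ be the mean of $y$ under the density proportional to the integrand in \eqref{eq:FK}. By Jensen's inequality,
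\[
S(t,x+h)\le S(t,x)+h(x-\bar y)/2s+Ls|h|/2+h^2/4s .
\]
Letting $h\to0$ from both sides gives $|S_x-(x-\bar y)/2s|\le Ls/2$. This proves \eqref{eq:semi} and, with $s=t$, the last assertion. Since $S\ge-1$, optimising \eqref{eq:semi} in $h$ with $s=\sigma$ gives $|S_x|\le L+\sqrt{(S+1)/\sigma}$. So $\sqrt{S+2}$ is Lipschitz with a constant depending only on $w$, and \eqref{eq:lip} follows.
\end{proof}

Now take $\e_n\to0$, kernels $\psi_n\in\mathcal K(c_n)$ with $c_n\to0$, and solutions $u_n$. Assume either that $S_n(0,\cdot)$ converges locally uniformly to a locally Lipschitz function $S(0,\cdot)$, or that the initial conditions come from \eqref{eq:data}. In the second case put $S(0,0)=0$ and $S(0,x)=\infty$ for $x\ne0$.

\begin{lem}\label{lem:limit}
Along a subsequence, $u_n\,dx\,dt$ converges vaguely to a measure $\nu_t(dx)\,dt$, and $S_n$ converges to a continuous function $S\ge0$. The latter convergence is locally uniform in $t\ge0$ in the first case, and in $t>0$ in the second. With $V(t,\cdot)=\psi_w*\nu_t$, for $0\le s<t$,
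\begin{equation}\label{eq:DP}
S(t,x)=\min_{\gamma(t)=x}\Big(S(s,\gamma(s))+\int_s^t\big(\tfrac14\dot\gamma^2+V(r,\gamma(r))-1\big)dr\Big).
\end{equation}
Let $Z_t=\{x:S(t,x)=0\}$. For almost every $t$, $\nu_t$ is carried by $Z_t$, and $V(t,\cdot)=1$ on $Z_t$.
\end{lem}

\begin{proof}
The local masses are bounded, so $\nu$ exists. For every continuous path, $\int V_n(r,\gamma(r))dr$ converges to $\int V(r,\gamma(r))dr$. The convergence is uniform on compact sets of paths, since $|\partial_xV_n|\le L$. Apply \eqref{eq:FK} and \eqref{eq:laplace} along any sequence $(t_n,x_n)\to(t,x)$. This gives the convergence of $S_n$ and \eqref{eq:DP} for $s=0$, hence for all $s$. In the second case we use that the initial supports shrink to $\{0\}$ and that $\e_n\log\int u_n(0,\cdot)\to0$. We have $S\ge0$ because $u_n\le e/\e_n$, and $\nu$ vanishes where $S>0$.

Since $V$ is uniformly Lipschitz in $x$, almost every $t$ is a Lebesgue point of $V(\cdot,x)$ for all $x$. Fix such a $t$ and $z\in Z_t$. The constant path gives $0\le\int_t^{t+h}(V(r,z)-1)dr$, so $V(t,z)\ge1$. A minimiser ending at $(t,z)$ gives $0\ge\int_{t-h}^t(V(r,\gamma(r))-1)dr$, so $V(t,z)\le1$.
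\end{proof}

We call $(S,\nu)$ a \emph{limit solution}, and the points of $Z_t$ its \emph{zeros}. Statements about $\nu_t$ and $V(t,\cdot)$ are meant for almost every $t$. Since $V=1$ on the support of $\nu_t$, every interval of length at most $1-w$ has mass at most $1$. Comparing with the last point of the support in $(-\infty,y]$ also gives
\begin{equation}\label{eq:left}
\int_{(-\infty,y]}\psi_w(y-z)\,\nu_t(dz)\le1\qquad\text{for all }y .
\end{equation}
The shape of the kernel enters through the identity
\begin{equation}\label{eq:force}
wV_x(t,y)=\nu_t\big((y+1-w,y+1)\big)-\nu_t\big((y-1,y-1+w)\big).
\end{equation}
We call these two intervals the \emph{right} and \emph{left windows} of $y$. In particular $|V_x|\le1/w$.

\begin{lem}\label{lem:min}
Let $\gamma$ be a minimiser in \eqref{eq:DP} ending at $(t,x)$.
\begin{enumerate}
\item[(M1)] $\dot\gamma$ is Lipschitz. For almost every $r$, $\frac12\ddot\gamma(r)$ lies between the one-sided derivatives of $V(r,\cdot)$ at $\gamma(r)$.
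\item[(M2)] $\frac12\dot\gamma(t)=S_x(t,x)$ if this derivative exists. If $x\in Z_t$, then $\dot\gamma(t)=0$ and $S(t,x+h)\le C|h|^{3/2}$ for $|h|\le t^2$.
\item[(M3)] If $s<t$ and $S_x(s,\cdot)\ge f$ near $\gamma(s)$, with $f$ continuous, then $\frac12\dot\gamma(s)\ge f(\gamma(s))$.
\item[(M4)] If $S_x(t,\cdot)\ge f$ on a right neighbourhood of $x$, with $f$ continuous, then $\liminf\partial_xS_n(t_n,x_n)\ge f(x)$ whenever $(t_n,x_n)\to(t,x)$.
\end{enumerate}
\end{lem}

\begin{proof}
Varying $\gamma$ by non-negative and non-positive test functions gives $\partial_x^-V\le\frac12\ddot\gamma\le\partial_x^+V$, which is (M1). Next move one endpoint of $\gamma$ by $h$, interpolating linearly over a time $|h|^{1/2}$. This gives
\begin{align*}
S(t,x+h)&\le S(t,x)+\tfrac12\dot\gamma(t)h+C|h|^{3/2},\\
S(s,\gamma(s)+h)&\ge S(s,\gamma(s))+\tfrac12\dot\gamma(s)h-C|h|^{3/2},
\end{align*}
and (M2) and (M3) follow. For (M4), use \eqref{eq:semi} with $s=h^{1/2}$, let $n\to\infty$, and then let $h\downarrow0$.
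\end{proof}

The next lemma says that the mass of the leading colony can only move to the right. It uses the equation before the limit. Fix a smooth $\chi:\R\to[0,1]$ which equals $1$ on $[-\frac34,\frac1{10}]$ and is supported in $[-\frac45,\frac3{20}]$. Let $E=[-\frac45,-\frac34]\cup[\frac1{10},\frac3{20}]$, and let $\pi_t^n$ be the probability measure proportional to $\chi u_n(t,\cdot)$.

\begin{lem}\label{lem:mono}
Suppose that $S>0$ on $[0,T]\times[\frac3{20},2]$, and that $\max_{t\le T}S(t,y)<\min_{[0,T]\times E}S$ for some $y\in(-\frac34,\frac1{10})$. Then along a subsequence, $\pi^n_t\to\pi_t$ for $t=0$ and almost every $t\le T$, where $\pi_t$ is stochastically non-decreasing in $t$. Moreover $\chi\nu_t$ is a multiple of $\pi_t$.
\end{lem}

\begin{proof}
Write $\langle\cdot\rangle$ for averages under $\pi_t^n$, and let $f$ be smooth and non-decreasing. Then
\[
\frac d{dt}\langle f\rangle=\e_n\frac{\int u_n\big((f\chi)''-\langle f\rangle\chi''\big)}{\int\chi u_n}-\frac1{\e_n}\big(\langle fV_n\rangle-\langle f\rangle\langle V_n\rangle\big).
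\]
The first term is $O(\e_n)$, because $\int_Eu_n$ is exponentially smaller than $\int\chi u_n$. On the support of $\chi$, the mass to the right of $\frac3{20}$ contributes an exponentially small amount to $V_n$. The rest of $V_n$ is non-increasing there, since $\psi_n$ is non-increasing on $[-0.95,\infty)$. Its covariance with $f$ is therefore non-positive. Thus $\frac d{dt}\langle f\rangle\ge-o(1)$, and Helly's theorem gives the convergence and the monotonicity. The last claim follows because $\int\chi u_n$ converges weakly-$*$ in $t$, while $\langle f\rangle$ converges boundedly almost everywhere.
\end{proof}

We also need control far ahead of the front, where locally uniform limits give no information.

\begin{lem}\label{lem:far}
Let $\delta\in(0,\frac1{100}]$. Suppose that $|S_x(0,x)|\le\Lambda(1+|x|)$ on $\R$ and $S_x(0,x)\ge g(x-\delta)$ for $x\ge\delta$. Then the solution of \eqref{eq:eps} satisfies $S(t,x)\ge x/5-3$ for $t\le2$. There is $R=R(w)$ such that $S_x(t,x)\ge g(x-0.9)$ for $t\le1.1$ and $x\ge R$.
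\end{lem}

\begin{proof}
Initially $S\ge x/5-1/2$. Comparison with the equation in which $V=0$ gives $S\ge x/5-1/2-26t/25$. Together with $|V_x|\le L$, this implies $|V_x|\le Ce^{-2x}$ for $t\le2$.

Let $G(y)=g(y-\delta)-Ae^{-2y}$, and put $z=\e u_x+G(x-t/2)u=(G-S_x)u$. If $A=A(w)$ is large, then $z\le0$ initially and $|V_x|\le G'/20$. A calculation gives
\[
\e z_t-\e^2z_{xx}-(1-V-2\e G')z=\e u\big((2G-\tfrac12)G'-\e G''-V_x\big).
\]
The right-hand side is non-positive, since $G\le\frac15$, $G'>0$ and $-G''\le2G'$. So $z_+$ is a subsolution of $\e z_t=\e^2z_{xx}+z$ with at most exponential growth, and hence vanishes. Thus $S_x\ge G(x-0.55)$ for $t\le1.1$, and this exceeds $g(x-0.9)$ for large $x$.
\end{proof}

\section{One jump in the limiting problem}\label{sec:one}

We choose $s_*>0$ small in terms of $w$, and then take $\delta>0$ small in terms of $w$ and $s_*$. Put $\eta=\delta^{5/4}$ and $\beta=\delta^{9/8}$, so that $\delta^{3/2}\ll\eta\ll\beta\ll\delta$. In this section $o(\cdot)$ refers to $\delta\to0$.

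The first lemma concerns a leading colony near $0$ and its predecessor near $-1$. It makes no assumption on the solution to the left of $-1$.

\begin{lem}\label{lem:shield}
Let $p\in[\delta,\frac32\delta]$ and $p'=p+3\beta$. Suppose that a limit solution satisfies:
\begin{enumerate}
\item[(H1)] $S(0,2\delta)\le\eta$ and $S(0,-1)\le\sqrt\delta$;
\item[(H2)] every limit point of $\pi_0^n$ is carried by $[0,\infty)$;
\item[(H3)] $S_x(0,y)\ge(y-p)/20$ and $S_x(0,y-1)\ge(y-p)/20$ for $y\in(p,\frac13)$.
\end{enumerate}
Suppose also that $T\le2$ and that there are no zeros in $[\frac14,\infty)$ before time $T$. Then the following hold for $t\le T$.
\begin{enumerate}
\item[(a)] There are no zeros in $(p'-1,-\frac34]\cup(p',\frac14]$. The restriction of $\nu_t$ to $(p'-1,\infty)$ is $m(t)\pi_t$, where $\pi_t$ is a stochastically non-decreasing family of probability measures on $[0,p']$.
\item[(b)] $S(t,2\delta)\le\eta$, $\ \int_0^T(1-m)\le\eta$, and $S(t,-1)\le S(0,-1)+C\delta$.
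\item[(c)] If a minimiser stays in $[-1,1-w+2\delta]$ during $[s,t]$, then
\[
S(t,\gamma(t))\ge S(s,\gamma(s))+\frac{(\gamma(t)-\gamma(s))^2}{4(t-s)}-C\sqrt\delta .
\]
\item[(d)] $S(t,y)\ge\frac1{48}\operatorname{dist}(y,\{-1,-\frac23,0,\frac13\})^2-C\sqrt\delta$ for $y\in[-1,-\frac23]\cup[0,\frac13]$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $P(t)=p+\beta(1+t)$, so that $P\le p'<2\delta$. Let $t^*$ be the first time at which either $Z_t$ meets $[P(t)-1,-\frac34]\cup[2\delta,\frac14]$, or $\min_ES(t,\cdot)\le\delta^{1/4}$. If there is no such time up to $T$, put $t^*=T$. By (H3), $t^*>0$. We prove the conclusions up to time $t^*$, and check that neither event occurs at $t^*$.

\emph{The leading colony.} Before $t^*$ there is no mass to the right of $2\delta$. By \eqref{eq:left}, $V(t,2\delta)\le1$, and so $S(t,2\delta)\le\eta$. By Lemma~\ref{lem:mono} and (H2), the mass to the right of $-\frac34$ has the form $m(t)\pi_t$, with $\pi_t$ non-decreasing and carried by $[0,2\delta]$. All other mass is out of range of $2\delta$. Thus $V(t,2\delta)=m(t)$, and
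\[
0\le S(t^*,2\delta)\le\eta-\int_0^{t^*}(1-m).
\]
Suppose that $y\in Z_t$ with $t\le t^*$ and $P(t)<y\le\frac14$. Both windows of the points near $y$ carry no mass at earlier times. By (M1) and (M2), a minimiser ending at $(t,y)$ is constant. This contradicts (M3) and (H3). So there is no such zero, and $\pi_t$ is carried by $[0,P(t)]$. Since a left window has mass at most $1$, \eqref{eq:force} now gives
\begin{equation}\label{eq:shield}
V_x(t,y)\ge-(1-m(t))/w\qquad\text{for }P(t)-1<y<-1+w .
\end{equation}

\emph{There is almost no growth within its range.} Applying \eqref{eq:left} at $-1+2\delta$ gives $V(t,-1)\le1+C\delta$. This completes (b). It also shows that
\[
\int_s^t(V(r,-1)-1)\,dr\ge-S(s,-1)\ge-C\sqrt\delta .
\]
We have $V\ge m$ on $[-1+w+2\delta,1-w]$. Combining this with \eqref{eq:shield} and $|V_x|\le1/w$,
\[
V(t,y)\ge V(t,-1)-(1-m(t))-C\delta\qquad\text{on }[-1,1-w+2\delta].
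\]
Integrating along a minimiser proves (c). For (d), follow a minimiser backwards until it reaches an endpoint of the interval or time $0$, and use (c). At time $0$, (H3) gives $S\ge(y_0-p)_+^2/40$ at distance $y_0$ from the left endpoint. In particular, (d) shows that $\min_ES(t^*,\cdot)>\delta^{1/4}$.

\emph{The predecessor cannot advance.} Suppose that a minimiser $\gamma$ ends at time $t^*$ at a zero in $[P(t^*)-1,-\frac34]$. Since $\dot\gamma(t^*)=0$, we have $\gamma>P-1$ on a maximal non-empty interval $(s,t^*)$. By (d) and (c), $\gamma<-1+w$ there. Then \eqref{eq:shield} and (M1) give $\dot\gamma\le2\eta/w<\beta$ on this interval, so $\gamma-P$ is decreasing. Hence $s=0$ and $\gamma(0)\ge p+\beta-1$. Now (M3) and (H3) give $\beta/20\le\frac12\dot\gamma(0)\le\eta/w$, which is false.
\end{proof}

For the rest of this section we assume (H1), (H2) and
\begin{equation}\label{eq:slopes}
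\begin{gathered}
|S_x(0,y)|\le\Lambda(1+|y|)\ \text{ on }\R,\qquad S_x(0,y)\ge g(y-\delta)\ \text{ for }y>\delta,\\
S_x(0,y-1)\ge(y-\delta)/20\ \text{ for }\delta<y<\tfrac13 .
\end{gathered}
\end{equation}

\begin{lem}\label{lem:fan}
Let $\gamma$ be a minimiser ending at $(t,x)$, where $t\le1.1$ and $x>b\ge1$. Suppose that $\ddot\gamma(s)\ge-2F(s)$ whenever $\gamma(s)>b$, where $F\ge0$. Then
\[
\tfrac12\dot\gamma(t)+\int_0^tF\ge\min\Big(\frac{x-b}{2.2},\ g(x-\tfrac12)\Big).
\]
\end{lem}

\begin{proof}
Call the left-hand side $\varrho$. On the last excursion of $\gamma$ above $b$ we have $\dot\gamma\le2\varrho$. If it starts at $b$, then $x-b\le2.2\varrho$. Otherwise it starts at time $0$. Then $\varrho\ge g(\gamma(0)-\delta)$ by (M3), and $\gamma(0)\ge x-2.2\varrho$. Either $\varrho\ge\frac15$ or $\gamma(0)-\delta\ge x-\frac12$, and the claim holds in both cases.
\end{proof}

Let $\tau$ be the first time at which there is a zero in $[\frac14,\infty)$. Put $\bar\tau=\tau+2s_*$, $p_1=\delta+3\beta$ and $p_2=\delta+6\beta$. Lemma~\ref{lem:shield} applies up to time $\min(\tau,2)$ with $p'=p_1$, and we keep its notation $m$ and $\pi$. We now locate the new colony.

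\begin{lem}\label{lem:birth}
We have $\sigma\le\tau\le1+\eta$, and
\begin{equation}\label{eq:old}
S_x(\tau,y)\ge(y-p_1)/11\qquad\text{for }p_1<y<\tfrac25 .
\end{equation}
The following hold for $t\in[\tau,\bar\tau]$.
\begin{enumerate}
\item[(a)] The zeros in $(p_2,\infty)$ form a non-empty subset of $[1,1+p_2]$. A minimiser ending at one of them is non-decreasing and at least $1$ on $[\tau-\sigma,t]$.
\item[(b)] The mass $m_+(t)=\nu_t([1,1+p_2])$ satisfies $\int_\tau^{\bar\tau}(1-m_+)\le\eta$.
\item[(c)] $S(t,0)\le C\delta$, and there are no zeros in $[-1+\frac34w,-\frac34]$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the path which moves from $2\delta$ to $1+2\delta$ at speed $2$ and then stops. Before time $\min(\tau,2)$ it sees $V\le1$ while moving and $V=0$ afterwards. Since $S\ge0$, this gives $\tau\le1+\eta$.

As $S\ge0$ and $V\ge0$, a minimiser which ends at a zero at a time $t\in[\tau,\bar\tau]$ satisfies
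\begin{equation}\label{eq:short}
S(\tau,\gamma(\tau))\le2s_*,\qquad|\gamma-\gamma(t)|\le4s_*\ \text{ on }[\tau,t].
\end{equation}
With Lemma~\ref{lem:shield}(d), this proves the second part of (c). Lemma~\ref{lem:fan} with $F=0$ gives
\begin{equation}\label{eq:new}
S_x(\tau,x)\ge\min\big((x-1-p_1)/2.2,\ g(x-\tfrac12)\big)\qquad\text{for }x>1+p_1 .
\end{equation}
So $Z_\tau\subset(-\infty,1+p_1]$, and by \eqref{eq:short} there are no zeros beyond $1.1$ up to time $\bar\tau$. Therefore $V_x\le0$ on $(0,\infty)$ before $\tau$, and on $(0.11,\infty)$ before $\bar\tau$.

Let $\gamma$ end at a zero $y\ge\frac17$ at a time $t\in[\tau,\bar\tau]$. By \eqref{eq:short}, $\gamma\ge\frac18$ on $[\tau,t]$. Let $s_0$ be its last visit to $0$, or put $s_0=0$ if there is none. On $[s_0,t]$ the path is concave with final velocity zero, so it is non-decreasing. Let $s_1$ be the first time in $[s_0,\tau]$ at which $\gamma\ge1-w+2\delta$, or put $s_1=\tau$ if there is none. By \eqref{eq:slopes}, $S(0,y_0)\ge\min(y_0,1)^2/16-o(1)$ for $y_0\ge0$. So Lemma~\ref{lem:shield}(c) gives
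\[
t-s_1\ge S(s_1,\gamma(s_1))\ge\tfrac1{21}\min(\gamma(s_1),1)^2-o(1).
\]
Since $s_*$ is small, this excludes $s_1=\tau$. Hence $\gamma(s_1)\ge0.99$ and $t-s_1\ge0.046$, so that $s_1+2w\le\tau-\sigma$.

Suppose that $\gamma<1$ throughout $[s_1,s_1+2w]$. Then its left window contains the whole leading colony, so $\ddot\gamma\le-2m/w$. As $\dot\gamma\ge0$, the path would advance by at least $4w-4\eta>w$, which is impossible. Thus $\gamma\ge1$ on $[\tau-\sigma,t]$. In particular $\tau\ge\sigma$, and there are no zeros in $[\frac17,1)$.

Next let $\gamma$ end at $(\tau,y)$ with $p_1<y<\frac25$. The straight path from $(0,2\delta)$ shows that $S(\tau,y)\le y^2/4\tau+C\delta$. By Lemma~\ref{lem:shield}(c), the last excursion of $\gamma$ above $p_1$ therefore does not reach $1-w$. On $(p_1,1-w)$ we have $V_x=0$, so this excursion has a constant velocity $2\varrho$. It starts either at $p_1$, or at time $0$ at a point $y_0$ with $\varrho\ge(y_0-p_1)/8$. In both cases $y-p_1\le(8+2\tau)\varrho$, which proves \eqref{eq:old}.

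We now apply Lemma~\ref{lem:shield} with the origin moved to $(\tau,1)$, and with $p=p_1$ and $T=2s_*$. Condition (H3) follows from \eqref{eq:old} and \eqref{eq:new}. Condition (H2) holds because the zeros in $[\frac15,\infty)$ at time $\tau$ form a non-empty subset of $[1,1+p_1]$. For (H1), we have $S(\tau,1+2\delta)\le C\delta^{3/2}$ by (M2), and the straight path from $(\tau-\delta,2\delta)$ gives $S(\tau,0)\le C\delta$.

The lemma gives all the remaining claims except that the set in (a) is non-empty. If it were empty at time $t$, take the last earlier time at which it contains a point $z$. After that time $V(\cdot,z)\le2\delta/w<1$. This gives $S(t,z)<0$, a contradiction.
\end{proof}

So far the error has increased from $\delta$ to $\delta+o(\delta)$. The next result shows that, measured from the new colony, it has strictly decreased.

\begin{prop}\label{prop:contract}
Let $t_1\in[\tau+s_*,\bar\tau]$, and let $d$ lie in the convex hull of $Z_{t_1}\cap[1,\infty)$. Then $S(t_1,d+2\delta)<\eta$ and $S(t_1,d-1)<\sqrt\delta$. Moreover, for some $\zeta>0$,
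\begin{align}
S_x(t_1,d+y)&\ge g(y-\delta)+\zeta&&\text{for }\delta<y<R+1,\label{eq:c1}\\
S_x(t_1,d-1+y)&\ge(y-\delta)/20+\zeta&&\text{for }\delta<y<0.34.\label{eq:c2}
\end{align}
\end{prop}

\begin{proof}
The first two bounds follow from (M2) and Lemma~\ref{lem:birth}(c). Let $C_1=(1+8/\sigma)/\sigma$, and define the absolute constant $\kappa$ by $(1+2.2C_1)\kappa=\frac18$. We distinguish two cases:
\begin{enumerate}
\item[(A)] $d\ge1+\kappa\delta$, where we put $b=1+p_2$;
\item[(B)] $d<1+\kappa\delta$, where we put $b=1+\kappa\delta$.
\end{enumerate}
In case (A) the shift of the origin absorbs the error. In case (B) we shall see that both colonies are narrow.

Since $S(t,y)\le S(0,y)+3t$, the function $S$ is bounded on $[0,2]\times[0,R+3]$ by a constant depending only on $w$. By choosing $s_*$ small, we may therefore assume that minimisers ending in $[0,R+3]$ move as little as we please during $[\tau,\bar\tau]$.

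\emph{Step 1: little mass lies to the right of $b-1$.} Put
\[
F(s)=w^{-1}\nu_s\big((b-1,2\delta)\big),\qquad I=\int_0^{t_1}F .
\]
In case (A), $I=0$. In case (B), there is a zero in $[1,b)$ at time $t_1$. By Lemma~\ref{lem:birth}(a), its minimiser stays in $[1,b)$ during $[\tau-\sigma,t_1]$, so $\ddot\gamma\le-2F$ there. Its final velocity is zero, and hence
\[
\kappa\delta\ge\int_{\tau-\sigma}^{t_1}(s-\tau+\sigma)(-\ddot\gamma(s))\,ds\ge\sigma\int_{\tau-\sigma/2}^{t_1}F .
\]
Before time $\tau$ we have $wF(s)=m(s)\pi_s((b-1,\infty))$, and the second factor is non-decreasing. Also $m\le1$ and $\int_{\tau-\sigma/2}^\tau m\ge\sigma/4$. So $F(s)\le\frac4\sigma\int_{\tau-\sigma/2}^\tau F$ for $s\le\tau-\sigma/2$, and it follows that $I\le C_1\kappa\delta$. Thus
\begin{equation}\label{eq:b}
b+2.2I\le1+\delta/8\ \text{ in case (B)},\qquad b+2.2I<d+\delta\ \text{ in both cases}.
\end{equation}

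\emph{Step 2: the slope ahead of the new colony.} We have $V_x\ge-F$ on $(b,\infty)$ before $\tau$, and on $(b,\frac32)$ before $\bar\tau$. By Lemma~\ref{lem:fan}, for $t\in[\tau,t_1]$ and $b<x<1.4$,
\[
S_x(t,x)\ge\min\big((x-b)/2.2,\ g(x-\tfrac12)\big)-I .
\]
For $x\ge1.4$ the same holds with $I+2s_*/w$ in place of $I$. Since $s_*$ and $I$ are small, \eqref{eq:b} gives \eqref{eq:c1}. In case (B) it also shows that all zeros in $[1,\infty)$ lie in $[1,1+\delta/8]$ throughout $[\tau,t_1]$.

\emph{Step 3: the force on the old colony.} We claim that $V_x(s,\cdot)\ge f(s)$ on $(q,w)$ for $s\in[\tau,t_1]$, where
\begin{align*}
q&=p_2,&f&=-(1-m_+)/w&&\text{in case (A)},\\
q&=\delta/4,&f&=-(1-m_+)/w+\delta m_-/8w^2&&\text{in case (B)},
\end{align*}
and $m_-(s)=\nu_s([-\frac34,\kappa\delta])$. For $y\in(q,w)$, the right window of $y$ contains the mass $m_+$. Let $m_0\le1$ be the mass of its left window. Case (A) is immediate from \eqref{eq:force}.

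In case (B) we need $m_0\le1-\delta m_-/8w$. This is clear if $m_0=0$. Otherwise take a point $z$ of the support of $\nu_s$ in the left window. It is within distance $1-\delta/8$ of every point of $[-\frac34,\kappa\delta]$. Therefore $1=V(s,z)\ge m_0+\delta m_-/8w$, as required.

Put $D=2\int_\tau^{t_1}\int_s^{t_1}f(r)\,dr\,ds$. In both cases $\int_s^{t_1}f\ge-\eta/w$, so $D\ge-C\eta$. In case (B) we can do better. By Lemma~\ref{lem:birth}, $V(s,0)\le\frac34+m_-(s)+wF(s)$, whereas $\int_s^{t_1}(V(r,0)-1)dr\ge-S(s,0)\ge-C\delta$. Thus $\int_s^{t_1}m_-\ge(t_1-s)/4-C\delta$, and so $D\ge\delta s_*^2$ in case (B).

\emph{Step 4: the slope ahead of the old colony.} Let $\gamma$ be a minimiser ending at $(t_1,y)$ with $y\in[\delta,w/2]$, and let $v=\dot\gamma(t_1)$. The path stays below $w$ during $[\tau,t_1]$. On its last excursion above $q$ in this time interval, $\dot\gamma(s)\le v-2\int_s^{t_1}f$. If it visits $q$, then $y-q\le v_++C\eta$. If not, then
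\[
y\le\gamma(\tau)+2s_*v_+-D,\qquad\gamma(\tau)\le p_1+5.5\,\dot\gamma(\tau)_+\le p_1+5.5\,v_++C\eta,
\]
by \eqref{eq:old} and (M3). In either event,
\[
6v_+\ge y-q',\qquad\text{where }q'=\max(q,p_1-D)+C\eta .
\]
In case (A), $q'=\delta+o(\delta)$. In case (B), $q'\le(1-s_*^2)\delta+o(\delta)$. So $0<q'<d-1+\delta$ in both cases, and $S_x(t_1,y)\ge(y-q')/12$ for $d-1+\delta<y\le w/2$.

Finally, if $y\in[w/2,0.35]$, then \eqref{eq:old} and $|V_x|\le1/w$ give $\frac12v\ge(\gamma(\tau)-p_1)/11-2s_*/w\ge y/12$. This proves \eqref{eq:c2}.
\end{proof}

\section{An invariant set}\label{sec:inv}

We return to \eqref{eq:eps}. Let $\mathcal T=\mathcal T(\delta,\e)$ be the set of positive, locally Lipschitz functions $v$ such that \eqref{eq:basic} holds, $S(0,\cdot)=-\e\log v$ satisfies (H1) and \eqref{eq:slopes}, and
\begin{equation}\label{eq:quant}
\int_{-4/5}^0v\le\e\int_0^{1/10}v .
\end{equation}
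All these conditions are linear inequalities in $v$, so $\mathcal T$ is convex. By the Arzel\`a--Ascoli theorem it is compact for locally uniform convergence.

Let $u$ be the solution started from $v\in\mathcal T$. Define $t_1=t_1(v)$, $d=d(v)$ and $\mathcal Hv$ by
\[
\int_0^{t_1}\!\int_{1/2}^\infty u\,dx\,dt=s_*,\qquad\int_{1/7}^du(t_1,x)\,dx=\frac\e2\int_{1/7}^\infty u(t_1,x)\,dx,\qquad\mathcal Hv=u(t_1,d+\cdot).
\]

\begin{prop}\label{prop:inv}
For each small $\delta$ there is $c(\delta)>0$ such that the following hold whenever $\e\le c(\delta)$ and $\psi\in\mathcal K(c(\delta))$.
\begin{enumerate}
\item[(a)] For every $v\in\mathcal T$ we have $t_1\in[\sigma,1.1]$, $|d-1|\le2\delta$ and $\mathcal Hv\in\mathcal T$. The bound \eqref{eq:lip} holds at time $t_1$. The maps $t_1$, $d$ and $\mathcal H$ are continuous on $\mathcal T$.
\item[(b)] If the initial condition comes from \eqref{eq:data}, then $u(t,1-\delta/2+\cdot)\in\mathcal T$ for some $t\le1$.
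\end{enumerate}
\end{prop}

\begin{proof}
Apart from continuity, it suffices to take any sequence with $\e_n,c_n\to0$ and prove the claims for large $n$ along a subsequence. We may therefore assume that there is a limit solution.

(a) The limit satisfies the assumptions of Section~\ref{sec:one}. By Lemma~\ref{lem:far}, no mass escapes to $+\infty$. Lemma~\ref{lem:birth} then shows that $t_1(v_n)$ exists and, along a subsequence, converges to some
\begin{equation}\label{eq:t1}
t_1\in[\tau+s_*,\ \tau+s_*+\eta].
\end{equation}
At time $t_1(v_n)$, only an exponentially small fraction of the mass in $[\frac17,\infty)$ lies outside any given neighbourhood of $Z_{t_1}\cap[1,1+p_2]$. So $d(v_n)$ converges, along a subsequence, to a point $d$ in the convex hull of this set. For the same reason, $\mathcal Hv_n$ satisfies \eqref{eq:quant}.

Condition (H1) for $\mathcal Hv_n$ follows from the strict inequalities in Proposition~\ref{prop:contract}. Lemma~\ref{lem:bounds} gives \eqref{eq:basic} and \eqref{eq:lip}. The lower bounds in \eqref{eq:slopes} follow from \eqref{eq:c1}, \eqref{eq:c2} and (M4) when $y\le R$, and from Lemma~\ref{lem:far} when $y\ge R$. Hence $\mathcal Hv_n\in\mathcal T$.

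For fixed $\e$ and $\psi$, solutions depend continuously on uniformly bounded initial conditions, in the locally uniform topology. Since $u>0$ and its right tail is uniformly small, $t_1$, $d$ and $\mathcal H$ are continuous.

(b) Now all minimisers start at the origin, and $Z_t\subset[-2t,2t]$. Let $\tau\ge\frac18$ be the first time at which there is a zero outside $(-\frac14,\frac14)$. Before $\tau$, $V$ equals the total mass $m\le1$ on $[-\frac12,\frac12]$. Since $0\le S(t,0)\le\int_0^t(m-1)$, we have $m=1$. A minimiser ending at a zero is constant, so $Z_t=\{0\}$ and $V=\psi_w$ before $\tau$. As in Lemma~\ref{lem:birth}, $\tau\le1$.

By symmetry there is a zero $y>0$ at time $\tau$. Its minimiser is not constant, so $y\in[1-w,1]$. After its last visit to $0$ the minimiser is concave and non-decreasing. If $y<1$, it spends time at most $w$ in $(1-w,1)$, where $\ddot\gamma=-2/w$. This would give $S(\tau,y)\ge(1-w)^2/4-w>0$. So $Z_\tau\cap(0,\infty)=\{1\}$.

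Minimisers are straight beyond $1$, so $S_x(\tau,x)\ge(x-1)/2$ for $x>1$. Also $S(\tau,y)=y^2/4\tau$ for $|y|\le\frac25$, since a path coming back from $\pm(1-w)$ costs more. Together with (M2), (M4) and Lemma~\ref{lem:bounds}, these facts show that $u_n(\tau,1-\delta/2+\cdot)\in\mathcal T$ for large $n$. The last assertion of Lemma~\ref{lem:bounds} supplies the slope bound at large distances.
\end{proof}

\section{Proofs of Theorems~\ref{thm:jump}--\ref{thm:puls}}\label{sec:proofs}

Given $v\in\mathcal T$, let $r_k$ and $x_k$ be the total time and shift after $k$ iterations of $\mathcal H$. Thus $u(r_k,x_k+\cdot)=\mathcal H^kv$. Put $T_k=r_k-s_*$.

To identify the pattern, we let $\delta$ tend to zero. Take $\delta_n\to0$, then $\e_n,c_n\le c(\delta_n)$ tending to zero, and $v_n\in\mathcal T(\delta_n,\e_n)$. Along a subsequence there is a limit solution, each $x_k$ tends to $k$, and $r_k$ and $T_k$ converge. In the next proposition $r_k$ and $T_k$ denote these limits.

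\begin{prop}\label{prop:exact}
For $k\ge2$ and $t\in[T_k,T_{k+1})$, we have $Z_t\cap[1,\infty)=\{1,2,\dots,k\}$.
\end{prop}

\begin{proof}
For $k\ge1$ we have $S(r_k,k)=S(r_k,k-1)=0$. By (M2), the limit solution restarted at $(r_k,k)$ satisfies the assumptions of Section~\ref{sec:one} for \emph{every} small $\delta$. Letting $\delta\to0$ in \eqref{eq:t1} shows that its time $\tau$ is $T_{k+1}-r_k$.

Call the gap $(j,j+1)$ \emph{sound} at time $t$ if $S(t,\cdot)$ vanishes at its ends, is positive inside, and satisfies $S_x(t,j+y)\ge ay$ for some $a>0$ and all small $y>0$. Let $\delta\to0$ in Lemmas~\ref{lem:shield} and~\ref{lem:birth}. For $k\ge2$, we find that the largest zero during $[T_k,T_{k+1})$ is $k$, and that $(k-1,k)$ is sound at time $T_k$.

Let $t^*$ be the infimum of the times $t$ at which some gap $(j,j+1)$, with $j\ge1$ and $T_{j+1}\le t$, contains a zero. During $[T_{j+1},t^*)$ we have $V(t,j+1)=\nu_t(\{j+1\})\le1$, and $V(t,j)\le1$ by \eqref{eq:left}. Since $S\ge0$, both values equal $1$, and $j$ and $j+1$ remain zeros. It is therefore enough to show that $t^*=\infty$. Suppose instead that $t^*\in[T_K,T_{K+1})$.

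We first check that each gap with $1\le j<K$ is sound at time $t^*$. During $[T_{j+1},t^*)$, \eqref{eq:force} gives $V_x\ge0$ on $(j,j+w)$. Hence $V\ge1$ on $[j,j+1]$, and $S$ remains positive inside the gap. For small $y>0$, a minimiser ending at $(t^*,j+y)$ has small cost. Its last excursion above $j$ in $[T_{j+1},t^*]$ therefore stays below $j+w$, and is convex. Using (M3) at time $T_{j+1}$ if necessary, its final velocity is at least a constant times $y$.

Now take $h>0$ small. As in \eqref{eq:short}, during $[t^*,t^*+h]$ the zeros in $[1,\infty)$ and their minimisers stay within $w/4$ of $\{1,\dots,K\}$.

We show that there are no zeros in $(j-w/2,j)$ during this time, successively for $j=K,K-1,\dots,2$. The right windows of these points carry no mass, so $V$ is non-increasing on this interval. If a minimiser $\gamma$ ended at such a zero, then $\max(\gamma,j)$ would have strictly smaller cost from time $t^*$. This would make $S$ negative.

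For $1\le j\le K$, let $\xi_j\in[0,w/4]$ be the greatest distance by which a zero near $j$ exceeds $j$ during $[t^*,t^*+h]$. Let $\xi=\max_j\xi_j$, and recall that $\xi_K=0$. Fix $j<K$ and let $m$ be the mass near $j+1$. Since $V(\cdot,j+1)\le m+\xi/w$ and $S(t^*,j+1)=0$, we have $\int_{t^*}^{t^*+h}(1-m)\le h\xi/w$. Also $V_x\ge-(1-m)/w$ on $(j+\xi_{j+1},j+w)$. So a minimiser ending at a zero in this interval has velocity at most $2h\xi/w^2$ on its last excursion there. This excursion starts either at $j+\xi_{j+1}$, or at time $t^*$, where (M3) and soundness apply. It follows that
\[
\xi_j\le\xi_{j+1}+C'h\xi ,
\]
with $C'$ independent of $h$. Summing gives $\xi\le KC'h\xi$, so $\xi=0$ for small $h$. This contradicts the definition of $t^*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:jump}]
We show that $\delta\le\theta/2$ and $c\le c(\delta)$ can be chosen so that the conclusions hold with $k=N+2$, for every solution started in $\mathcal T$. Since $\mathcal T$ is invariant, they then hold for all $k\ge N+2$. Proposition~\ref{prop:inv} gives the bounds on $x_{k+1}-x_k$ and $T_{k+1}-T_k$, and shows that our solution enters $\mathcal T$. The theorem follows after relabelling.

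If there is no such choice, there is a sequence of counterexamples as in Proposition~\ref{prop:exact}. Let $\mathcal I$ be any compact subinterval of the limiting interval $(T_k,T_{k+1})$. For $t\in\mathcal I$, the proposition and Lemma~\ref{lem:far} bound $S_n$ below by a positive constant on $[\frac32,\infty)$, outside any neighbourhood of $\{2,\dots,k\}$. This gives the exponential bound for large $n$.

For $2\le j\le k$, let $m_n(t)$ be the integral of $u_n$ against a smooth cut-off which equals $1$ near $j$ and is supported in $[j-\frac14,j+\frac14]$. On $\mathcal I$ we have $m_n\ge e^{-o(1)/\e_n}$, and the corresponding probability measure concentrates at $j$. All other mass within range concentrates at $j\pm1$, and $\psi_w(\pm1)=0$. Therefore
\[
\e_n\dot m_n=m_n\big(1-m_n+o(1)\big)\qquad\text{uniformly on }\mathcal I .
\]
So $m_n\to1$ locally uniformly in the interior of $\mathcal I$. As $\mathcal I$ is arbitrary, the mass bound also holds for large $n$, which is a contradiction.
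\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:noconv}]
Here we use the original variables. By Theorem~\ref{thm:jump}, $|X(t)-x_k|\le\theta\ell$ on $[T_k+\theta\ell,T_{k+1}-\theta\ell]$. So $X$ increases by at least $(1-3\theta)\ell$ between the times $T_k\pm\theta\ell$. Bramson's curve increases by at most $2\sqrt2\,\theta\ell$, and the second claim follows.

Suppose that $u(t,a(t)+\cdot)\to U$ locally uniformly. By parabolic estimates, a subsequence of $u(T_k+\theta\ell+t,x_k+x)$ converges to a solution $u_\infty$ on $[0,\ell/100]\times\R$. It is positive, and by Lemma~\ref{lem:far} it decays exponentially as $x\to\infty$. Since $a-X$ is bounded, $u_\infty(t,x)=U(x-\xi(t))$ for some function $\xi$. The integral $\int_{\xi(t)}^\infty u_\infty\,dx$ is constant, so $\xi$ is $C^1$. The equation then reads
\[
-\dot\xi\,U'=\tfrac12U''+U(1-\phi*U),
\]
so $\dot\xi$ is constant. The last point where $u_\infty=\frac12$ stays in $[-\theta\ell,\theta\ell]$, and hence $|\dot\xi|\le200\theta<1$. Thus $U$ is a positive travelling wave which vanishes at $+\infty$ and has speed less than $\sqrt2$. This contradicts \eqref{eq:HR}.
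\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:puls}]
Take $\delta$ and $c$ as in the proof of Theorem~\ref{thm:jump}, and return to the rescaled variables. For $n\ge1$ define
\[
\mathcal H_nv(x)=e^{-(x-n)_+^2/2\e}\,\mathcal Hv(x).
\]
The extra factor adds $(x-n)_+$ to $S_x$. By Proposition~\ref{prop:inv} and \eqref{eq:lip}, $\mathcal H_n$ maps the non-empty compact convex set $\mathcal T$ continuously into itself. By the Schauder--Tychonoff theorem it has a fixed point $v_n$.

This fixed point has a Gaussian right tail, so $A_n=\int e^{x/\e}v_n\,dx$ is finite. Since $V\ge0$, the solution started from $v_n$ satisfies $\int e^{x/\e}u(t,x)dx\le e^{2t/\e}A_n$. As $v_n\le\mathcal Hv_n$, this forces $d(v_n)\le2t_1(v_n)$. Any limit point $v$ of $(v_n)$ therefore satisfies $\mathcal Hv=v$ and $d\le2t_1$.

The solution started from $v$ satisfies $u(t+t_1,x+d)=u(t,x)$, and this identity extends it to all $t\in\R$. It is bounded and tends to $0$ as $x\to\infty$. If $d/t_1<a<2$, then $u(kt_1,akt_1)=v(k(at_1-d))\to0$, contrary to \eqref{eq:HR}. Hence $d=2t_1$, which is speed $\sqrt2$ in the original variables.

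Finally, $u(t,x)=u(t+kt_1,x+kd)$, where for very negative $x$ we may choose $k$ with $x+kd\in[0,d)$. So \eqref{eq:HR} gives $\liminf_{x\to-\infty}u(t,x)>0$. The conclusions of Theorem~\ref{thm:jump} hold because $v\in\mathcal T$.
\end{proof}

\end{document}
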